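# THE NILPOTENT TOWER OF A 3-MANIFOLD GROUP

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We show that the pro-$p$ completion of the fundamental group of any closed orientable 3-manifold is a free pro-$p$ product of cyclic groups, generalized quaternion groups and orientable Poincaré duality groups of dimension 3. Conversely, every such product is a limit of completed 3-manifold groups. When the lower central series stabilizes, this reduces to Teichner's classification of maximal nilpotent quotients.

## 1. INTRODUCTION

The structure theory of closed orientable 3-manifolds begins with the Kneser–Milnor decomposition. It writes the fundamental group as a free product of finite groups, infinite cyclic groups and aspherical 3-manifold groups. The nilpotent quotients need not reflect this decomposition. For example, there is a closed aspherical 3-manifold whose pro-$p$ completions are free of rank two [6]. One may still ask whether the tower of nilpotent quotients has a decomposition of its own.

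Teichner [14] determined the tower when it is eventually constant. The last term is then cyclic, a product $Q_{2^n}\times\mathbb Z/(2k+1)$, or a Heisenberg group. The hypothesis is a strong one, and it fails whenever $H_1$ needs four generators. In this paper we remove it, working one prime at a time. Let $\lambda_1G:=G$ and $\lambda_{n+1}G:=(\lambda_nG)^p[G,\lambda_nG]$ be the lower $p$-central series, and put $\mathbb F:=\mathbb F_p$.

**Theorem 1.** *Let $p$ be any prime and $G$ a pro-$p$ group. The following conditions are equivalent.*

(1) *$G$ is a free pro-$p$ product of finitely many groups, each of which is $\mathbb Z/p^n$, $\mathbb Z_p$, a generalized quaternion group $Q_{2^n}$ (if $p=2$), or an orientable pro-$p$ $PD_3$-group.*

(2) *$G$ is finitely generated, and for some $m\in H_3(G;\mathbb Z_p)$ the map $\cap\, m:H^1(G;\mathbb F)\to H_2(G;\mathbb F)$ is onto.*

(3) *For every $n$ there is a closed orientable 3-manifold whose fundamental group $\pi$ satisfies $\pi/\lambda_n\pi\cong G/\lambda_nG$.*

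*In particular, the pro-$p$ completion of every closed orientable 3-manifold group has the form* (1).

As in [12, I.4.5], a *pro-$p$ $PD_3$-group* is a finitely generated pro-$p$ group of cohomological dimension 3 for which $H^3(G;\mathbb F)\cong\mathbb F$ and the cup product $H^1\times H^2\to H^3$ is perfect. It is *orientable* if $H_3(G;\mathbb Z_p)\to H_3(G;\mathbb F)$ is onto. These groups play the part of the aspherical summands, and we do not try to classify them. The manifolds must be orientable: the products of a circle with $\mathbb{RP}^2$ and with the Klein bottle give $\mathbb Z_2\times\mathbb Z/2$ for $p=2$ and $\mathbb Z_p^2$ for odd $p$, respectively.

To recover Teichner's list, suppose that $\pi$ has a maximal nilpotent quotient $N$. Then $\hat\pi_p=\hat N_p$ is nilpotent, so there is at most one nontrivial factor in (1). If $N$ is finite, its Sylow subgroups are therefore cyclic or quaternion. If $N$ is infinite, every $\hat N_p$ is torsionfree of dimension 1 or 3. Hence $N$ is torsionfree of rank 1 or 3, that is, infinite cyclic or a Heisenberg group (including $\mathbb Z^3$).

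The closest earlier result without a stabilization hypothesis is due to Kochloukova and Zalesskii [7], as sharpened by Hillman and Kochloukova [6, Thm. A]. It says that the pro-$p$ completion of an orientable $PD_3$-group is cyclic, quaternion, infinite pro-2 dihedral or $PD_3$, or else has open subgroups of unbounded deficiency. The structure in the last case is left open in [6], as is the question whether the completion can have finite cohomological dimension greater than 3. Theorem 1 settles both, because completions of orientable $PD_3$-groups also satisfy (2).

**Corollary.** *Let $\pi$ be the fundamental group of a closed orientable 3-manifold, or an orientable $PD_3$-group, and let $G=\hat\pi_p$.*

(a) *The cohomological dimension of $G$ is $0$, $1$, $3$ or $\infty$.*

(b) *$G$ is virtually torsionfree, and its finite subgroups are cyclic or generalized quaternion. It is torsionfree if $H_1(\pi;\mathbb Z)$ has no $p$-torsion.*

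(c) *If $H^1(\pi;\mathbb F)$ has dimension at least 3 and is not a direct sum of two nonzero subspaces with vanishing mutual cup products, then $G$ is a $PD_3$-group.*

(d) *The maximal residually nilpotent quotient of $\pi$ is virtually torsionfree. Each of its finite subgroups is cyclic or of the form $Q_{2^n}\times\mathbb Z/(2k+1)$.*

There is also a version with boundary. Its last assertion was proved by Blomer, Linnell and Schick [1] for links whose linking diagram is connected mod $p$.

**Theorem 2.** *Let $M$ be a compact orientable 3-manifold and $G$ the pro-$p$ completion of $\pi_1M$. Then $G$ is the free pro-$p$ product of a group as in* (1) *and a group of cohomological dimension at most 2. If $M$ is the exterior of any link in $S^3$, then $\operatorname{cd}G\le2$.*

The equivalence of (2) and (3) is a pro-$p$ variant of a theorem of Turaev [15] and is close to the profinite theorem of Sawin and Wood [11]. The new content of Theorem 1 is that (2) implies (1). In place of the sphere theorem we use the following result.

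**Theorem 3.** *A finitely generated pro-$p$ group $G$ with $H^1(G;\mathbb F[[G]])\ne0$ splits over a finite subgroup.*

A pro-$p$ analogue of Stallings' theorem on ends is stated in Wingberg's preprint [17], while Weigel and Zalesskii [16] describe such a theorem as missing. We give a complete proof which makes no use of [17]. From [16] we borrow the idea of splitting virtually free quotients and passing to a limit. The essential step is to produce these quotients from a cohomology class.

Section 2 carries out this step and proves Theorem 3. Section 3 reduces Theorem 1 to three Propositions and derives the Corollary. The Propositions and Theorem 2 are proved in Section 4.

## 2. Some pro-$p$ group theory

Subgroups of pro-$p$ groups are closed, maps are continuous, and generation is topological. All profinite spaces and modules are inverse limits of sequences of finite ones. We write $\mathbb F[[Z]]$ for the profinite vector space on a profinite space $Z$, and $W_K$ for the coinvariants of a $K$-module $W$.

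Homology commutes with inverse limits. For finitely generated groups, continuous cohomology in degrees $\le2$ commutes with inverse limits of finite modules [8, 2.7.6]. A pro-$p$ group $G$ is free if $H_2(G;\mathbb F)=0$. A profinite $\mathbb F[[G]]$-module $W$ is free, that is, a product of copies of $\mathbb F[[G]]$, if $H_1(G;W)=0$. General references are [8] and [10].

We need three facts about a finitely generated free pro-$p$ product $G=G_1\amalg\dots\amalg G_s$. See [8, §4.1], [4, Thm. 4.4] and [9, §4], respectively.

- (F1) In positive degrees, the homology of $G$ with trivial coefficients is the direct sum of the homologies of the $G_i$.
- (F2) A finitely generated, freely indecomposable subgroup of $G$ is isomorphic to $\mathbb Z_p$ or is conjugate into some $G_i$.
- (F3) The normalizer of a nontrivial subgroup of $G_i$ lies in $G_i$.

By (F3), a group with nontrivial center is freely indecomposable.

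**Lemma 1.** *Let a pro-$p$ group $G$ act on a profinite space $Z$, with point stabilizers $G_z$.*

(a) *Let $Z'\subset Z$ be closed and invariant, and put $L:=\mathbb F[[Z]]/\mathbb F[[Z']]$. Then $H_1(G;L)$ is generated by the images of the maps $H_1(G_z;\mathbb F)\to H_1(G;L)$ induced by $1\mapsto z$, for $z\notin Z'$. In particular, $L$ is free if $G$ acts freely on $Z\setminus Z'$.*

(b) *If the action is transitive, then $\mathbb F[[Z]]^G$ is zero for infinite $Z$, and is spanned by the sum of all points for finite $Z$.*

*Proof.* Write $Z$ as the limit of finite quotient $G$-sets $Z_i$, and let $z_i\in Z_i$ be the image of $z$.

(a) Assume first that $Z'=\emptyset$. Let $\phi$ be a functional on $H_1(G;L)$ which kills the given images. For large $i$ it comes from compatible functionals $\phi_i$ on $H_1(G;\mathbb F[Z_i])$. These define compatible characters of the groups $G_{z_i}$ which vanish on $G_z=\bigcap G_{z_i}$, and hence on $G_{z_i}$ for some $i$. The set of $z$ for which a given $i$ works is open and grows with $i$. By compactness one $i$ works for all $z$, and then $\phi_i=0$ by Shapiro's lemma.

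If $Z'\neq\emptyset$, collapse it to a point $*$ and use $\mathbb F[[Z/Z']]\cong\mathbb F{*}\oplus L$.

(b) The invariants of $\mathbb F[Z_i]$ are spanned by the sum of the points. The transition maps multiply these sums by $|Z_{i+1}|/|Z_i|$, a power of $p$. □

The next lemma is the main tool of the paper.

**Lemma 2.** *Let $G$ be a finitely generated pro-$p$ group, $U$ an open normal subgroup, and $c:G\to\mathbb F[[G]]^r$ a 1-cocycle. There is a normal subgroup $K$ of $G$, contained in $U$, such that $U/K$ is free and $c(K)$ maps to zero in $\mathbb F[[G/K]]^r$.*

*Proof.* Put $X:=G\times\{1,\dots,r\}$ and $W:=\mathbb F[[X]]=\mathbb F[[G]]^r$. Let $Y$ be the profinite space $W$ with the affine action
$$g*y:=gy+c(g).$$
Let $K$ be generated by the stabilizers $U_y$, $y\in Y$. It is normal in $G$. For $u\in U_y$, the element $c(u)=(1-u)y$ maps to zero in $\mathbb F[[G/K]]^r$. The zero set of a cocycle is a subgroup, so the same holds for all $u\in K$.

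A finite subgroup $Q\subset G$ fixes a point of $Y$, because $W$ is a free $Q$-module and so $H^1(Q;W)=0$. In particular, $K$ contains every finite subgroup of $U$. We show in three steps that $\Phi:=U/K$ is free.

*Step 1: a filtration of $\mathbb F[[Y]]$.* Identify $\mathbb F[[Y]]$ with the completed group algebra $R$ of the additive group $W$, and write $[w]\in R$ for the group element $w$. For a finite set $Z$, the group algebra of the additive group $\mathbb F[Z]$ is
$$\mathbb F[t_z:z\in Z]/(t_z^p),\qquad t_z:=[z]-1.$$
Its grading by degree is natural in $Z$. In the limit we obtain
$$R=\prod_{n\ge0}L_n,\qquad L_n=\mathbb F[[X_n]]/\mathbb F[[X_n']].$$
Here $X_n$ is the $n$-th symmetric power of the space $X$, and $X_n'$ is the closed subset where some point occurs at least $p$ times. We have $L_0=\mathbb F$. For $n\ge1$ the stabilizer of a point of $X_n$ is finite, since it acts freely on a nonempty finite subset of $X$.

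Put $R_n:=\prod_{j\ge n}L_j$. The linear action of $G$ on $W$ preserves the grading of $R$. The affine action of $g$ is the linear one followed by multiplication with $[c(g)]\in1+R_1$. So for the affine action we have exact sequences of $G$-modules
$$0\to R_{n+1}\to R_n\to L_n\to0, \tag{$*$}$$
where $L_n$ carries the action induced from $X_n$.

If a subgroup fixes $y\in Y$, multiplication with $[y]$ takes its linear action to its affine action and induces the identity on each $R_n/R_{n+1}$. Thus $(*)$ splits over every point stabilizer of $Y$, and hence over every finite subgroup.

*Step 2: coinvariants.* The map $H_1(K;R_n)\to H_1(K;L_n)$ is onto for all $n$. For $n=0$ this holds because $K$ is generated by point stabilizers of $Y$. For $n\ge1$, Lemma 1 shows that $H_1(K;L_n)$ is generated by classes coming from finite subgroups, and over these $(*)$ splits. Therefore the sequences
$$0\to(R_{n+1})_K\to(R_n)_K\to(L_n)_K\to0$$
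are exact.

*Step 3: freeness.* For $n\ge1$ the group $\Phi$ acts freely on $K\backslash X_n$, because $K$ contains the finite subgroups of $U$. By Lemma 1, the module
$$(L_n)_K=\mathbb F[[K\backslash X_n]]/\mathbb F[[K\backslash X_n']]$$
has $H_1(\Phi;(L_n)_K)=0$. By Step 2, $(R_1)_K=\varprojlim(R_1/R_n)_K$ is a limit of iterated extensions of these modules. Hence $H_1(\Phi;(R_1)_K)=0$.

The group $\Phi$ also acts freely on $K\backslash Y$, by the definition of $K$. So the middle term of
$$0\to(R_1)_K\to\mathbb F[[K\backslash Y]]\to\mathbb F\to0$$
is a free module, and $H_2(\Phi;\mathbb F)\cong H_1(\Phi;(R_1)_K)=0$. □

The quotients $G/K$ are described by the following theorem of Herfort and Zalesskii [5]. Its last sentence is [18, Thm. 3.10].

**Theorem 4.** *A finitely generated pro-$p$ group $\bar G$ with a free open subgroup is the pro-$p$ completion of the fundamental group $\Gamma$ of a finite graph of finite $p$-groups. Every finite subgroup of $\bar G$ is conjugate into a vertex group.*

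Replacing the vertex and edge groups by their images, we may assume that they embed in $\bar G$. Then $\Gamma$ has a free normal subgroup of $p$-power index, so $\Gamma\subset\bar G$. After contracting edges we may also assume that the graph is *reduced*: the group of an edge which is not a loop is a proper subgroup of both adjacent vertex groups.

We say that $G$ *splits over* a subgroup $E$ in either of two cases:

- $G=A\amalg_EB$, for proper subgroups $A,B$ containing $E$;
- $G=\mathrm{HNN}(A,E,t)$, for a subgroup $A$ and an element $t$ with $E,\,tEt^{-1}\subset A$.

Both are defined by the usual universal property for homomorphisms to finite $p$-groups. A group which splits over the trivial subgroup is $\mathbb Z_p$ or a nontrivial free product.

**Lemma 3.** *Let $G$ be a finitely generated pro-$p$ group and $b\geq1$. Suppose that every open normal subgroup contains a normal subgroup $K$ of $G$ such that $G/K$ splits over a subgroup of order at most $b$. Then $G$ splits over a subgroup of order at most $b$.*

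*Proof.* Choose such subgroups $K_i\subset\lambda_iG$. After passing to a subsequence, all the splittings have the same type. Suppose that they are amalgams, and let $A_i,B_i,E_i\subset G$ be the preimages of their constituents. After passing to a further subsequence, their images in each finite quotient of $G$ are eventually constant.

These images define subgroups $A,B,E$ of $G$ with $E\subset A\cap B$, $|E|\le b$ and $G=\langle A,B\rangle$. Both $A$ and $B$ are proper, since properness is detected in $G/\lambda_2G$.

Let homomorphisms from $A$ and $B$ to a finite $p$-group $S$ agree on $E$. Choose an open normal subgroup $V$ such that they kill $A\cap V$ and $B\cap V$, and such that all of the finitely many homomorphisms $G\to S$ kill $V$. For large $i$ the maps
$$A_i/K_i\to AV/V\to S,\qquad B_i/K_i\to BV/V\to S$$
are defined and agree on $E_i/K_i$. They give a homomorphism $G\to S$. It factors through $G/V$, so it extends the given maps. Thus $G=A\amalg_EB$.

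For HNN extensions, replace $B_i$ by a lift $t_i$ of the stable letter, and replace the map on $B$ by a prescribed image of $t=\lim t_i$. The argument is otherwise unchanged. □

*Proof of Theorem 3.* Let $c:G\to\mathbb F[[G]]$ represent a nonzero class. Choose an open normal subgroup $V$ such that this class stays nonzero in $H^1(G;\mathbb F[G/V])$. For any open normal $U\subset V$, take $K$ from Lemma 2. By Lemma 3 it suffices to split $\bar G:=G/K$ over a subgroup of order at most $[G:V]$.

The cocycle $c$ descends to $\bar G$ and defines an affine action on $\mathbb F[[\bar G]]$. Let $\Gamma\subset\bar G$ be as in Theorem 4, with Bass–Serre tree $T$. Finite subgroups have fixed points in the affine action, so there is a $\Gamma$-map $f$ from the vertices of $T$ to this affine space. For an oriented edge $e$ from $v$ to $w$, let $\omega(e)\in\mathbb F[G/V]$ be the image of $f(w)-f(v)$. This is an equivariant 1-cochain on $T$.

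Any equivariant 1-cochain $\eta$ gives a cocycle of $\Gamma$, by summing $\eta$ along the path from a base vertex $v_0$ to $\gamma v_0$. Its class $[\eta]\in H^1(\Gamma;\mathbb F[G/V])$ does not depend on $v_0$. The cocycle extends continuously to $\bar G$, since it amounts to a homomorphism to the finite $p$-group $\mathbb F[G/V]\rtimes G/V$.

The class $[\omega]$ is the one induced by $c$, and it is nonzero because $\Gamma$ is dense. Write $\omega$ as the sum of its restrictions to the edge orbits. For some edge $e$, the restriction $\omega_e$ to the orbit of $e$ has $[\omega_e]\ne0$.

We claim that $\Gamma_e\cap(V/K)=1$. Otherwise $f(w)-f(v)$ is fixed by a subgroup $C\subset V/K$ of order $p$. It then lies in $(\sum_{x\in C}x)\,\mathbb F[[\bar G]]$, which maps to zero in $\mathbb F[G/V]$, and so $\omega_e=0$. The claim follows, and $|\Gamma_e|\le[G:V]$.

Collapsing the other edge orbits writes $\Gamma$ as an amalgam or HNN extension over $\Gamma_e$. Taking closures does the same for $\bar G$. In the amalgam case, the cocycle of $\omega_e$ vanishes on either given factor for a suitable base vertex. It is not identically zero, so neither factor is dense. □

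## 3. Outline of the proof of Theorem 1

Call $m\in H_3(G;\mathbb Z_p)$ a *fundamental class* if it is as in (2). Our model is Crisp's decomposition of $PD_3$-complexes [3], in which ends are handled by splitting and torsion by a study of centralizers. We first extend the defining property to all coefficients.

**Lemma 4.** *Let $G$ be finitely generated with fundamental class $m$. For every profinite $\mathbb Z_p[[G]]$-module $W$, cap product with $m$ gives an epimorphism $H^1(G;W)\to H_2(G;W)$ and a monomorphism $H^2(G;W)\to H_1(G;W)$.*

*Proof.* For $W=\mathbb F$ the second map is dual to the first, up to sign. An extension $0\to W'\to W\to W''\to0$ gives a ladder, commutative up to sign:
$$
\begin{array}{ccccccccccc}
H^1(W')&\to&H^1(W)&\to&H^1(W'')&\to&H^2(W')&\to&H^2(W)&\to&H^2(W'')\\
\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
H_2(W')&\to&H_2(W)&\to&H_2(W'')&\to&H_1(W')&\to&H_1(W)&\to&H_1(W'').
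\end{array}
$$
By the four lemma, the two assertions for $W'$ and $W''$ imply those for $W$. This proves them for finite modules, whose composition factors are all $\mathbb F$. The general case follows by taking limits, since $H^1$ of a finite module is finite. □

Suppose that $G=G_1\amalg G_2$. By (F1), a class $m$ is a sum $m_1+m_2$, and
$$x\cap m=(x|_{G_1}\cap m_1)+(x|_{G_2}\cap m_2).$$
So $m$ is a fundamental class if and only if $m_1$ and $m_2$ are.

Each factor listed in (1) has a fundamental class. For $\mathbb Z_p$ take $m=0$, and for an orientable $PD_3$-group use the definition. The finite groups act freely on $S^3$, and we take the image of the fundamental class of the quotient. Thus (1) implies (2).

For the converse, the minimal number of generators is additive under free products. We may therefore assume that $G$ is freely indecomposable.

**Case I**: $G$ is finite.

Take an exact sequence $0\to W\to F_1\to F_0\to\mathbb Z_p\to0$ with $F_i$ finitely generated and free over $\mathbb Z_p[G]$. By Lemma 4,
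$$\mathbb Z/|G|\cong H^2(G;W)\hookrightarrow H_1(G;W)\cong H_3(G;\mathbb Z_p)\cong H^4(G;\mathbb Z).$$
As in [14], $G$ then has periodic cohomology and is cyclic or generalized quaternion [2, VI.9].

**Case II**: $G$ is infinite.

The following result shows that $G$ is torsionfree.

**Proposition 1.** *An infinite pro-$p$ group which satisfies* (2) *and has an element of order $p$ is a nontrivial free product.*

**Case IIa**: $H^1(G;\mathbb F[[G]])\ne0$.

By Theorem 3, $G$ splits over the trivial group. Being indecomposable, it is $\mathbb Z_p$.

**Case IIb**: $H^1(G;\mathbb F[[G]])=0$.

**Proposition 2.** *In this case $G$ is an orientable $PD_3$-group.*

Hence (2) implies (1). Theorem 1 is completed by

**Proposition 3.** *Conditions* (2) *and* (3) *are equivalent. Moreover, the pro-$p$ completion of an orientable $PD_3$-group satisfies* (2).

*Proof of the Corollary.* The group $G$ has the form (1), so (a) follows from (F1).

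By (F2), finite subgroups are conjugate into finite factors. So the kernel of the map onto the direct product of the finite factors is torsionfree. A nontrivial finite factor contributes torsion to $H_1(G;\mathbb Z_p)=H_1(\pi;\mathbb Z)\otimes\mathbb Z_p$. This proves (b).

In (c), the cup product condition excludes a nontrivial free product, and the dimension excludes cyclic and quaternion groups.

The group in (d) embeds in $\prod_p\hat\pi_p$, and by (b) only finitely many factors have torsion. A finite subgroup of this product is the product of its Sylow subgroups, each of which embeds in the corresponding factor. So (d) follows from (b). □

## 4. Proofs of the Propositions

We begin with three lemmas on subgroups $C$ of order $p$ in a finitely generated pro-$p$ group $G$. For a profinite $C$-space $Z$, the inclusion of the fixed set induces an isomorphism
$$\mathrm{Hom}(C,\mathbb F[[Z^C]])\cong H^1(C;\mathbb F[[Z]]).$$
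This is clear for finite $Z$, where the other orbits are free, and it follows in general by taking limits. After choosing a generator of $C$ we get
$$H^1(C;\mathbb F[[G/C]])=\mathbb F[[N_G(C)/C]].$$
This identification is natural for quotients of $G$ in which $C$ embeds.

**Lemma 5.** *Let $\chi\in H^1(G;\mathbb F[[G/C]])$.*

(a) *If $\chi|_C\ne0$, then $N_G(C)$ is finite and $\chi|_C$ is a multiple of the sum of all elements of $N_G(C)/C$.*

(b) *If $\chi|_C=0$, then $\chi|_Q=0$ for every finite subgroup $Q$.*

*Proof.* (a) The group $N_G(C)$ centralizes $C$, since $|\mathrm{Aut}\,C|$ is prime to $p$. So it acts on $\mathbb F[[N_G(C)/C]]$ by translation. It fixes every class restricted from $G$, and Lemma 1(b) applies.

(b) Let $V$ be a sufficiently small open normal subgroup. By compactness, each of the finitely many subgroups of $Q$ which fixes a point of $G/VC$ then fixes a point of $G/C$. Such a subgroup is trivial or conjugate to $C$, so $\chi$ vanishes on it. By Shapiro's lemma, $\chi|_Q$ maps to zero in $H^1(Q;\mathbb F[G/VC])$. Now take the limit over $V$. □

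**Lemma 6.** *Let $C_1,\dots,C_r$ have order $p$, let $\chi_j\in H^1(G;\mathbb F[[G/C_j]])$, and let $U$ be an open normal subgroup which meets each $C_j$ trivially. There is a quotient $\bar G=G/K$, with $K\subset U$ and $U/K$ free, such that the image of each $\chi_j$ in $H^1(G;\mathbb F[[\bar G/C_j]])$ is inflated from a class $\bar\chi_j$ of $\bar G$.*

*Proof.* Embed $\mathbb F[[G/C_j]]$ in $\mathbb F[[G]]$ by $gC_j\mapsto\sum_{x\in C_j}gx$. Cocycles representing the $\chi_j$ then form a cocycle $G\to\mathbb F[[G]]^r$, to which we apply Lemma 2. The same formula embeds $\mathbb F[[\bar G/C_j]]$ in $\mathbb F[[\bar G]]$, compatibly with the projections. Hence the induced cocycles with values in $\mathbb F[[\bar G/C_j]]$ vanish on $K$. □

In the next lemma it matters that $m$ is a $p$-adic class and not just a class mod $p$.

**Lemma 7.** *If $G$ has a fundamental class $m$, then for every $C$ of order $p$ there is a $\chi\in H^1(G;\mathbb F[[G/C]])$ with $\chi|_C\ne0$.*

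*Proof.* By Lemma 4 we can choose $\chi$ with
$$0\ne\chi\cap m\in H_2(G;\mathbb F[[G/C]])=H_2(C;\mathbb F)\cong\mathbb F.$$
Suppose that $\chi|_C=0$. Take an open normal $U$ with $U\cap C=1$, put $V:=UC$, and let $K$ and $\bar\chi$ be given by Lemma 6. By Lemma 5(b), $\bar\chi$ vanishes on all finite subgroups of $G/K$.

Let $\chi_V\in H^1(G;\mathbb F[G/V])$ be the image of $\chi$. Under Shapiro's isomorphism it is a homomorphism $V\to\mathbb F$ which factors through $V/K$ and kills the finite subgroups of $V/K$. By Theorem 4, the quotient of $V/K$ by the subgroup that these generate is free. So the homomorphism lifts to $\mathbb Z_p$. In other words, $\chi_V$ lifts to $H^1(G;\mathbb Z_p[G/V])$.

It follows that $\chi_V\cap m\in H_2(V;\mathbb F)$ lifts to $H_2(V;\mathbb Z_p)$. This class is the image of $\chi\cap m$ under the inclusion $C\subset V$. Applying the retraction $V\to V/U=C$, we see that $\chi\cap m$ lifts to $H_2(C;\mathbb Z_p)=0$. This is a contradiction. □

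*Proof of Proposition 1.* By Lemmas 5 and 7, every subgroup of order $p$ has finite normalizer. Hence every nontrivial finite subgroup has finite centralizer, and therefore finite normalizer.

*Step 1.* We find a finite subgroup $Q\ne1$ such that
$$N_G(C)\subset Q\quad\text{for every subgroup }C\subset Q\text{ of order }p. \tag{$**$}$$

Let $C$ have order $p$. A finite subgroup containing $C$ has a central subgroup $C'$ of order $p$. It lies in $N_G(C')$, and $C'\subset N_G(C)$. So only finitely many finite subgroups contain $C$.

Suppose that two distinct ones, $Q_1$ and $Q_2$, are maximal, and choose them with $D:=Q_1\cap Q_2$ as large as possible. Then $N_G(D)$ lies in a maximal finite subgroup $Q_3$. For $i=1,2$ we have $Q_3\cap Q_i\supset N_{Q_i}(D)\supsetneq D$. This forces $Q_1=Q_3=Q_2$, which is absurd.

Thus every subgroup of order $p$ lies in a unique maximal finite subgroup, and that subgroup contains its normalizer. Any maximal finite subgroup $Q$ satisfies $(**)$.

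*Step 2.* We transfer $(**)$ to virtually free quotients. Let $U$ be any open normal subgroup with $U\cap Q=1$ and $[G:U]>|Q|$. Let $C_1,\dots,C_r$ be the subgroups of order $p$ in $Q$, with classes $\chi_j$ from Lemma 7. Take $\bar G=G/K$ and $\bar\chi_j$ from Lemma 6.

The element $\bar\chi_j|_{C_j}$ is the image of $\chi_j|_{C_j}$ under
$$\mathbb F[N_G(C_j)/C_j]\to\mathbb F[[N_{\bar G}(C_j)/C_j]].$$
This map is injective, because $N_G(C_j)\subset Q$ and $Q$ embeds in $\bar G$. Hence $\bar\chi_j|_{C_j}\ne0$. By Lemma 5(a), $N_{\bar G}(C_j)/C_j$ is finite and each of its elements occurs in $\bar\chi_j|_{C_j}$. So $N_G(C_j)$ maps onto $N_{\bar G}(C_j)$, and $(**)$ holds in $\bar G$.

It follows that a finite subgroup $D\subset\bar G$ which meets $Q$ nontrivially lies in $Q$. Indeed, take $C\subset D\cap Q$ of order $p$ and $C'$ central of order $p$ in $D$. Then $C'\subset N_{\bar G}(C)\subset Q$, and so $D\subset N_{\bar G}(C')\subset Q$.

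*Step 3.* We split $\bar G$. Let $\Gamma\subset\bar G$ come from a reduced graph as in Theorem 4, with Bass–Serre tree $T$. After a conjugation, $Q$ lies in a vertex stabilizer $\Gamma_v$, and then $Q=\Gamma_v$ by Step 2. Since $\bar G\ne Q$, some edge $e$ of $T$ joins $v$ to a vertex $w$.

Suppose that $\Gamma_e\ne1$. By Step 2 we have $\Gamma_w\subset\Gamma_v$, so $\Gamma_w=\Gamma_e$. As the graph is reduced, $e$ projects to a loop. Thus $w=tv$ for an element $t$ of infinite order, and $tQt^{-1}\subset Q$. A nontrivial power of $t$ then centralizes $Q$, contrary to $(**)$.

Hence $\Gamma_e=1$. If the image of $e$ does not separate the graph, $\Gamma$ has a free factor $\mathbb Z$. If it does, $\Gamma$ is a free product of two groups which contain $\Gamma_v\neq1$ and $\Gamma_w\ne1$. In both cases $\bar G$ splits over the trivial group.

Since $U$ can be arbitrarily small, Lemma 3 with $b=1$ shows that $G$ splits over the trivial group. It has torsion, so it is a nontrivial free product. □

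*Proof of Proposition 2.* Let $W$ be a profinite $\mathbb F[[G]]$-module, and choose $0\to W'\to F\to W\to0$ with $F$ free. We have $H^0(G;F)=0$ by Lemma 1(b), $H^1(G;F)=0$ by assumption, and $H_j(G;F)=0$ for $j>0$. Up to sign, cap product with $m$ is the composite
$$H^1(G;W)\hookrightarrow H^2(G;W')\hookrightarrow H_1(G;W')\cong H_2(G;W),$$
where the second map is injective by Lemma 4. By the same lemma the composite is onto, so it is bijective for every $W$. Applying this to $W'$, we find that
$$\cap\, m:\ H^0(G;W)\cong H^1(G;W')\cong H_2(G;W')\cong H_3(G;W)$$
is also bijective for every $W$. Applying this in turn to $W'$ gives
$$H_4(G;W)\cong H_3(G;W')\cong H^0(G;W')=0.$$

Now take $W=\mathbb F$. We see that $\operatorname{cd}G=3$, that the reduction of $m$ generates $H_3(G;\mathbb F)\cong\mathbb F$, and that the cup product $H^1\times H^2\to H^3$ is perfect. □

*Proof of Proposition 3.* Coefficients are in $\mathbb F$ unless shown. For a discrete or pro-$p$ group $\pi$ and $n\ge2$, there is Stallings' natural exact sequence [13]
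$$H_2(\pi)\to H_2(\pi/\lambda_n\pi)\to\lambda_n\pi/\lambda_{n+1}\pi\to0. \tag{$\dagger$}$$
It shows that $H_2(\pi)$ and $H_2(\pi/\lambda_l\pi)$ have the same image in $H_2(\pi/\lambda_n\pi)$ whenever $l>n$. Put $S_n:=G/\lambda_nG$, and let $J_n\subset H_2(S_n)$ be the image of $H_2(G)$.

Assume (3). Then $S_2$ is finite, so $G$ is finitely generated. Let $B_n$ be the finite set of classes $\mu\in H_3(S_n;\mathbb Z_p)$ for which $\cap\,\mu:H^1(S_n)\to H_2(S_n)$ has image $J_n$.

Take a manifold $M$ which realizes $S_{n+1}$. Then $H^1(M)=H^1(S_n)$, and $H_2(M)$ maps onto $J_n$. By Poincaré duality, the image of $[M]$ lies in $B_n$. So the $B_n$ form an inverse system of nonempty finite sets. For $m$ in its limit, the image of $\cap\, m:H^1(G)\to H_2(G)$ is finite and dense, which proves (2). Only Poincaré duality was used here, so the same argument applies to the completion of an orientable $PD_3$-group.

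Assume (2), and fix $n\ge2$. Represent the image of $m$ in $H_3(S_n;\mathbb Z_p)=H_3(S_n;\mathbb Z)$ by a map $M\to K(S_n,1)$ from a closed oriented 3-manifold. By taking connected sums, including sums with $S^1\times S^2$, we arrange that $M$ is connected and that $\pi:=\pi_1M\to S_n$ is onto. Among such maps, choose one with $\dim H_1(M)$ minimal.

We claim that $H_1(M)\to H_1(S_n)$ is an isomorphism. If not, some knot in $M$ is trivial in $S_n$ but nonzero in $H_1(M)$. By duality its meridian is zero in the mod $p$ homology of its exterior. Integral surgery on the knot therefore lowers $\dim H_1(M)$. The map to $K(S_n,1)$ extends over the trace of the surgery, so the new manifold represents the same class, and its group still maps onto $S_n$. This contradicts minimality.

By Poincaré duality and (2), the image of $H_2(\pi)$ in $H_2(S_j)$ is now $J_j$ for $2\le j\le n$. For $j<n$ this is also the image of $H_2(S_n)$. Comparing $(\dagger)$ for $\pi$ and for $S_n$, we get $\pi/\lambda_j\pi\cong S_j$ for all $j\le n$ by induction. □

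*Proof of Theorem 2.* We may assume that $\partial M\neq\emptyset$. The double of $M$ retracts onto $M$, so $G$ is a subgroup of a free product as in (1). Write $G$ as a free product of indecomposable groups. By (F2), each of them is $\mathbb Z_p$ or embeds in one of the groups listed in (1).

Subgroups of cyclic and quaternion groups are again of these types. A subgroup of an orientable $PD_3$-group is an orientable $PD_3$-group if it is open, and has cohomological dimension at most 2 otherwise [12, I.4.5 and its exercises]. This proves the first assertion.

Now let $M$ be a link exterior. There are no nontrivial finite factors, since $H_1(M;\mathbb Z)$ is torsionfree. Suppose that $P$ is a $PD_3$ factor. The maps
$$H_2(\partial M;\mathbb F)\to H_2(M;\mathbb F)\to H_2(G;\mathbb F)\to H_2(P;\mathbb F)\ne0$$
are onto, so some boundary torus has nonzero image. The abelian subgroup of $G$ which it generates is not $\mathbb Z_p$ and survives the projection to $P$. By (F2) we may assume, after conjugating $P$, that it lies in $P$. In particular, $P$ contains the corresponding meridian $x\ne1$.

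Let $\Sigma$ be a torus with two holes. Cut the double of $M$ along the chosen boundary torus and insert $\Sigma\times S^1$, matching the circle factor with $x$. The resulting closed orientable manifold $M'$ retracts onto $M$, by pinching off the handle of $\Sigma$ and then folding. Let $G'$ be the pro-$p$ completion of $\pi_1M'$, and let $\rho:G'\to G$ be the induced retraction.

A nonseparating curve in the handle gives an element $y\in\ker\rho$ which commutes with $x$. It is nontrivial in $G'$, because the curve meets a torus in $\Sigma\times S^1$ exactly once.

By Theorem 1 and (F2), $P$ lies in a conjugate $P'$ of a factor of $G'$. Since $\operatorname{cd}P=3$, the group $P'$ is $PD_3$ and $P$ is open in it. The subgroup $P'\cap\ker\rho$ meets $P$ trivially, so it is finite and hence trivial. But it contains $y$ by (F3). This contradiction shows that $\operatorname{cd}G\le2$. □

*Remark.* Teichner's theorem has a rational companion [14, Thm. 2], but the implication from (2) to (1) fails for pronilpotent Lie algebras over $\mathbb Q$. Take the completed free product of two 3-dimensional abelian Lie algebras over $\mathbb Q(i)$, and let $\mathfrak g$ be the rational form for which conjugation exchanges the factors. The sum of the two fundamental classes is rational and satisfies the analogue of (2). Since $\dim H_3(\mathfrak g)=2$, the algebra is neither one-dimensional nor $PD_3$. It is not a free product either. Over $\mathbb Q(i)$, the only splitting of $H^1$ into two nonzero subspaces with vanishing mutual products is the given one, and its summands are not rational.
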